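\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}

\title[Extreme water flows with discontinuous vorticity]{Gravity water flows with discontinuous vorticity and an interface of extreme form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We continue the short interfacial gravity waves that Martin and Matioc found on two layers of constant vorticity to a global curve of solutions. We prove that the curve always ends at flows with a stagnation point on the interface, where the interface forms a right angle. If the two vorticities do not have opposite signs, then no wave on the curve overhangs, and each limiting interface has exactly one corner per period.
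\end{abstract}

\maketitle

\section{Introduction}\label{Sec1}

The subject of this paper is the steep waves that a jump in vorticity can carry. We consider two-dimensional periodic gravity waves on water of finite depth, made up of a bottom layer of constant vorticity $\gamma_1$ and a top layer of constant vorticity $\gamma_2\neq\gamma_1$. We follow a branch of such waves from the laminar flow at which it bifurcates to its singular end.

For irrotational flows the end of the branch is known. It is the Stokes wave of extreme form, whose crest is a stagnation point and a corner of $120^\circ$ \cite{AFT,Pl}. Rotational waves of large amplitude were obtained in \cite{CS04}, and in \cite{CS11} for discontinuous vorticities, in both cases without stagnation points. Stagnation points were admitted in \cite{W09,CV11}, and in the global theories \cite{CSV,Va,WW}, where the vorticity is continuous.

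The two features were combined by Martin and Matioc \cite{MM}, who constructed two-layer waves of small amplitude and small wavelength $L$ with critical layers. Their first main result, \cite[Theorem 3.4]{MM}, concerns $\gamma_2\ne0$ and gives a local curve of solutions on which the internal wave is much larger than the surface wave. Stagnation on the interface is outside the reach of that approach, since it destroys the Fredholm property of the linearization.

Two later papers continue such curves, and both arrive at a list of alternatives. For a channel with rigid walls, Doak, Matthies, Sewell and Wheeler \cite{DMSW} show that either stagnation is approached on the interface or a conformal parametrization of one of the layers degenerates. Their computations show corners or contact with a wall, and no overhanging waves. For the problem with a free surface, Fan, Mao and Wang \cite{FMW} prove that near a double root of the dispersion relation the branch can be a small closed loop. For $\gamma_1\gamma_2<0$ they also show that a branch of graphs either returns to a laminar flow or degenerates in one of several ways, among them stagnation, vanishing thickness of a layer, and unbounded slope.

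Similar questions arise for vortex patches. Their global branches were constructed in \cite{HMW}, and their singular points were studied in \cite{Ov,WZZ}. Huang, Tong and Zheng \cite{HTZ} have recently constructed rotating patches with right-angle corners. To the best of our knowledge, water flows with a corner on a vorticity interface have not been constructed before.

We work under the hypotheses of \cite[Theorem 3.4]{MM}, that is, $\gamma_2\neq0$, $\gamma_1\ne\gamma_2$, and $L$ small, and we decide between the alternatives. The bifurcating curve extends globally, all its flows have critical layers, and the minimal speed on the interface tends to zero along it, cf.\ Theorem \ref{MT1}. The flows converge along subsequences to solutions with a stagnation point on the interface and with an internal wave whose height is comparable to $L$. If $\gamma_1\gamma_2\geq0$, we obtain the full analogue of the Stokes conjecture: all interfaces are graphs, and each limiting one has exactly one singular point per period, a corner of $90^\circ$ pointing into the layer of stronger vorticity, cf.\ Theorem \ref{MT2}. If $\gamma_1\gamma_2<0$, the limiting interface again forms right angles at its stagnation points, cf.\ Theorem \ref{MT3}. In this case our result is less complete, because we do not exclude that the interface overhangs or that the right angles occur at a point of self-contact. By \cite{FMW}, the restriction on $L$ cannot simply be dropped. The other branches found in \cite{MM} are not considered here.

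In a first step we solve for the free surface, which leaves one equation for the tangent angle of the interface. This unknown was used for interfacial waves in \cite{ASW16}. We then apply analytic bifurcation theory \cite{Da,BT} together with a nodal property that is also found in \cite{DMSW}. Two further properties turn out to be preserved along the curve. The first comes from an Alexandrov--Serrin reflection in the line halfway between crest and trough, and it bounds the amplitude. The second is the monotonicity of the stream function divided by the depth below the crest, and it prevents overhanging. A quotient of this type was used by Huang and Tong \cite{HT} for vortex dipoles. The logarithmic mechanism that selects the right angle is known from \cite{Ov,ASW10,WZZ}. We give a direct proof, which also excludes cusps and flat singular points in our setting.

Section \ref{Sec2} contains the equations and the analytic setting. The global curve and its limits are constructed in Section \ref{Sec3}. The limits are described in Section \ref{Sec4} for $\gamma_1\gamma_2\geq0$ and in Section \ref{Sec5} for $\gamma_1\gamma_2<0$. Three technical lemmas are proved in the Appendix.

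\section{The governing equations}\label{Sec2}

In a frame moving with the wave speed $c$, the water occupies the domain $\Omega$ between the bed $y=-d$ and the free surface $y=h(x)$. An interface $\Sigma$, which need not be a graph, divides $\Omega$ into the bottom layer $\Omega_1$ and the top layer $\Omega_2$. All unknowns are even and $L$-periodic in $x$. We fix the gravity constant $g>0$ and the mean thicknesses $d_1,d_2>0$, with $d_1+d_2=d$. We seek a stream function $\psi\in C^1(\overline\Omega)$, with $\nabla\psi=(-v,u-c)$, such that
\begin{equation}\label{P}
\left\{\begin{array}{l}
\Delta\psi=\gamma_1\mathbf 1_{\Omega_1}+\gamma_2\mathbf 1_{\Omega_2}\quad\text{in the sense of distributions},\\
\psi\ \text{is constant on the bed, on $\Sigma$, and on the surface},\\
|\nabla\psi|^2+2gh\ \text{is constant on the surface},\\
\Omega_i\ \text{has area $Ld_i$ per period},\quad i=1,2.
\end{array}\right.
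\end{equation}
With the pressure $-\frac12|\nabla\psi|^2+\gamma_i(\psi-\psi|_\Sigma)-gy+\text{const}$ in $\Omega_i$, this gives a solution of Euler's equations with continuous velocity and pressure. As in \cite{DMSW,FMW} we prescribe the areas of the layers, whereas \cite{MM} ties the fluxes and the hydraulic head to the bifurcation parameter. This choice affects neither the bifurcation point nor the linear wave. We assume throughout that
\[
\gamma_2\neq0\qquad\text{and}\qquad\kappa:=\gamma_2-\gamma_1\neq0 .
\]

Let $\ell:=L/2\pi$. We take $x/\ell$ and $(y+d_2)/\ell$ as new coordinates and $(\psi-\psi|_\Sigma)/(\kappa\ell^2)$ as new stream function, keeping the old names, and we put
\[
\omega_i:=\gamma_i/\kappa,\qquad H_i:=d_i/\ell,\qquad \widetilde g:=g/(\kappa^2\ell).
\]
Then $\omega_2-\omega_1=1$ and $x\in\T:=\R/2\pi\mathbb Z$. The bed is $y=-H_1$, and the surface is $y=H_2+\zeta(x)$, where $\zeta$ has mean zero. If $D\subset\T\times\R$ denotes the region below $\Sigma$, the problem reads
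\begin{equation}\label{PS}
\left\{\begin{array}{l}
\Delta\psi=\omega:=\omega_2-\mathbf 1_D,\qquad \psi=0\ \text{on }\Sigma,\\
\psi\ \text{is constant on the bed and on the surface},\\
|\nabla\psi|^2+2\widetilde g\zeta\ \text{is constant on the surface},
\end{array}\right.
\end{equation}
where $\chi:=\mathbf 1_{\{y<0\}}-\mathbf 1_D$ has integral zero. The theorems on water flows are stated in the original variables. The lemmas and all proofs use the scaled ones, with $v:=-\psi_x$.

\medskip
\paragraph{\bf Laminar flow solutions}
Let $\omega_0(y):=\omega_1$ for $y<0$ and $\omega_0(y):=\omega_2$ for $y\geq0$. The laminar solutions are $\psi=\frac12\omega_0(y)y^2-\mu y$, with $\mu\in\R$. Their scaled speed at the surface is $U:=\omega_2H_2-\mu$. In the original variables this speed is
\begin{equation}\label{Lam}
\Lambda=\gamma_2d_2-\kappa\ell\mu,
\end{equation}
which is the parameter used in \cite{MM}.

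\medskip
\paragraph{\bf The analytic setting}
We introduce two constants $K,R\geq1$. They depend only on $\omega_2$ and will be fixed in \eqref{KR}. The bound $L_0$ on the wavelength is chosen last.

Let $\X$ be the space of odd continuous functions on $\T$, and let $\langle\cdot\rangle$ denote the mean over $\T$. To $\vt\in\X$ with $\langle\cos\vt\rangle>0$ we associate the curve $\Sigma$ parametrized by $z(s)=(\xi(s),\eta(s))$, where
\[
z'=\frac{(\cos\vt,\sin\vt)}{\langle\cos\vt\rangle},\qquad \xi(0)=0,\qquad \langle\eta\xi'\rangle=0 .
\]
Then $\xi$ is odd, $\eta$ is even, and $z(s+2\pi)=z(s)+(2\pi,0)$. We call $\vt$ \emph{admissible} if $z$ is injective on $\R$ and $|\eta|<R$. This is an open condition. For admissible $\vt$, symmetry and injectivity give $0<\xi<\pi$ on $(0,\pi)$, the normal $n:=(-\sin\vt,\cos\vt)$ points out of $D$, and $\chi$ has integral zero. We set
\[
M:=\int_0^\pi|\eta'|\sin\xi\,ds,\qquad
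a_k^\pm:=\frac1{2\pi k^2}\int_{-\pi}^{\pi}e^{\pm k\eta}\sin(k\xi)\,\eta'\,ds\quad(k\geq1).
\]

The fundamental solution of the Laplacian on $\T\times\R$ is
\begin{equation}\label{N}
N(x,y):=\frac1{4\pi}\log(2\cosh y-2\cos x)=\frac{|y|}{4\pi}-\frac1{2\pi}\sum_{k\geq1}\frac{e^{-k|y|}}k\cos kx .
\end{equation}
We look for the stream function in the form
\begin{equation}\label{psi}
\psi=\tfrac12\omega_0(y)y^2-\mu y+N*\chi+\phi+\text{const},\qquad\psi(z(0))=0,
\end{equation}
with $\phi$ harmonic. Then $\Delta\psi=\omega$. Since $\nabla\omega=n\,\delta_\Sigma$, we also have
\begin{equation}\label{grad}
\nabla\psi=\Big(0,\frac{\omega_1+\omega_2}2y-\mu\Big)+\int_{-\pi}^\pi N(\cdot-z(s))\,(-\eta'(s),\xi'(s))\,ds+\nabla\phi .
\end{equation}
The function $\phi$ accounts for the bed and the free surface.

\begin{lem}\label{L:surf}
There are constants $C,L_0>0$ with the following property. For $L\leq L_0$, $|\mu|<K$, and admissible $\vt$, there exist an even function $\zeta$ of mean zero and an even function $\phi$, harmonic between the bed and the surface, such that \eqref{psi} satisfies the last two lines of \eqref{PS}. With $\ve:=C(e^{-H_1}+e^{-H_2})$ it holds that
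\begin{align}
\|\phi\|_{C^3}+\|\partial_\mu\phi\|_{C^3(\{|y|\leq R\})}&\leq\ve\min\{M,1\},\label{phi}\\
\|\zeta-2U^{-1}e^{-H_2}a_1^+\cos x\|_{C^3}&\leq C\ell^2e^{-H_2}\min\{M,1\}.\label{zeta}
\end{align}
\end{lem}
\begin{proof} See the Appendix. \end{proof}

Note that $\ve\to0$ as $L\to0$. Since $|\chi|\leq1$, the functions $\psi$ are uniformly bounded in $C^{1+1/2}(\T\times[-R,R])$. What remains of \eqref{PS} is the condition that $\psi$ be constant on $\Sigma$, that is,
\begin{equation}\label{NP}
\cF(\mu,\vt):=(\nabla\psi\circ z)\cdot(\cos\vt,\sin\vt)=0 .
\end{equation}
We study this equation in the open set
\[
\cO:=\{(\mu,\vt)\in\R\times\X:\ |\mu|<K,\ \vt\text{ is admissible},\ -K<\partial_n\psi<0\text{ on }\Sigma\}.
\]
At a zero of $\cF$ we have $\nabla\psi=-|\nabla\psi|n$ on $\Sigma$. An interface is real-analytic near each of its points where $\nabla\psi\neq0$, by elliptic regularity and \cite[Theorem 3.1$'$]{KNS}, cf.\ \cite[Section 1.1]{DMSW}. Our arguments use only its $C^1$ regularity.

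\begin{lem}\label{L:F}
The map $\cF:\cO\to\X$ is real-analytic, and $\partial_\vt\cF$ is everywhere a Fredholm operator of index zero. For $0<\mu<K$ we have $\cF(\mu,0)=0$ and
\[
\partial_\vt\cF(\mu,0)[\sin ks]=\Big(\frac1{2k}-\mu+e_k(\mu)\Big)\sin ks,\qquad |e_k|+|e_k'|\leq2\ve,\quad k\geq1 .
\]
\end{lem}
\begin{proof} See the Appendix. \end{proof}

For small $L$ there is therefore exactly one $\mu_*\in[1/3,2/3]$ at which $\partial_\vt\cF(\mu,0)$ is not invertible, and $|\mu_*-1/2|\leq2\ve$. The kernel is spanned by $\vt_*:=-\sin s$, and the range is orthogonal to $\vt_*$. The transversality condition holds because $e_1'\neq1$. By \eqref{Lam}, $\mu_*$ corresponds to the root $\Lambda_*$ of the dispersion relation that tends to $\gamma_2d_2$ as $L\to0$. For $\gamma_2>0$ this is the root $\Lambda_1$ of \cite[Theorem 3.4]{MM}.

We use the theorem of Crandall and Rabinowitz \cite{CR} together with its global version, \cite[Theorem 9.1.1]{BT}, with the alternatives in the form given in \cite{CSV}.

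\begin{thm}[Dancer, Buffoni and Toland]\label{BT}
Let $\X$ be a real Banach space, let $\cO\subset\R\times\X$ be open, and let $\cF:\cO\to\X$ be real-analytic. Assume that:
\begin{enumerate}
\item[(a)] $\cF(\mu,0)=0$ whenever $(\mu,0)\in\cO$, and $\partial_\vt\cF$ is a Fredholm operator of index zero at every zero of $\cF$;
\item[(b)] for some $(\mu_*,0)\in\cO$, the kernel of $\partial_\vt\cF(\mu_*,0)$ is spanned by $\vt_*\neq0$, and $\partial_{\mu\vt}\cF(\mu_*,0)[\vt_*]$ is not in its range;
\item[(c)] $\cO$ is an increasing union of closed bounded sets $\cQ_j$, each of which meets $\cF^{-1}(0)$ in a compact set.
\end{enumerate}
Then the zeros with $\vt\ne0$ near $(\mu_*,0)$ lie on an analytic curve $(\mu_*+O(\tau),\tau\vt_*+O(\tau^2))$. The half $\tau\geq0$ of this curve extends to a continuous curve $\cC:[0,\infty)\to\cF^{-1}(0)$, which admits local real-analytic reparametrizations and has the following properties.
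\begin{itemize}
\item[$(i)$] Either $\cC$ is periodic, or for every $j$ we have $\cC(\tau)\notin\cQ_j$ for all large $\tau$.
\item[$(ii)$] There is a set $E\subset[0,\infty)$ without accumulation points such that, if $\cC(\tau)=\cC(\tau')$ with $\tau\notin E$ and $\tau'\neq\tau$, then $\cC$ is periodic and $\tau-\tau'$ is a multiple of its least period.
\end{itemize}
\end{thm}

In \cite{BT} the set $\cO$ contains the whole line $\R\times\{0\}$, and the parameter is not constant along the local curve. In our setting both requirements are met by a change of parameter. Indeed, $m:=-\psi_y(z(0))$ lies in $(0,K)$, equals $\mu$ when $\vt=0$, and satisfies $\partial_\mu m=1+O(\ve)$. So one may use $\log(m/(K-m))$ as parameter, adding to it a bounded linear functional of $\vt$ if necessary.

To verify (c), let $\cQ_j$ be the subset of $\cO$ defined by
\begin{gather*}
|\mu|\leq K-1/j,\qquad\|\vt\|_\infty\leq j,\qquad\langle\cos\vt\rangle\geq1/j,\qquad|\eta|\leq R-1/j,\\
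|z(s)-z(s')|\geq|s-s'|/j\quad\text{for all }s,s',\qquad 1/j-K\leq\partial_n\psi\leq-1/j\quad\text{on }\Sigma.
\end{gather*}
For the zeros in $\cQ_j$, the normal $n=-(\nabla\psi/|\nabla\psi|)\circ z$ is bounded in $C^{1/2}(\T)$. They therefore form a compact set, and Theorem \ref{BT} provides a curve $\cC$.

\section{Analysis of the bifurcation curve: the case $\gamma_2\neq0$ and $\gamma_1\neq\gamma_2$}\label{Sec3}

We use the notation
\[
\rho:=-\eta',\quad y_c:=\eta(0),\quad y_t:=\eta(\pi),\quad y_m:=\frac{y_c+y_t}2,\quad A:=y_c-y_t,\quad b:=\frac A2 .
\]
Let $\cN$ be the set of zeros of $\cF$ in $\cO$ with $\vt\neq0$ which satisfy
\begin{align}
&\rho\geq0\quad\text{on }[0,\pi],\label{N1}\\
&\mathbf 1_D(x,y_m+t)\leq\mathbf 1_D(x,y_m-t)\quad\text{for almost all }(x,t)\in\T\times(0,\infty).\label{N2}
\end{align}
The second condition holds for every graph, and it is the part of the graph property that we can preserve for all vorticities. On $\cN$ we have $M>0$ and $y_t<0<y_c$.

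\subsection{Nodal properties and a priori bounds}
By \eqref{grad} and symmetry,
\begin{equation}\label{v}
v=v_0-\phi_x,\qquad v_0:=\int_0^\pi G(\cdot,z(s))\rho(s)\,ds,
\end{equation}
where, for $p=(x,y)$ and $p'=(x',y')$,
\[
G(p,p'):=\frac1{4\pi}\log\frac{\cosh(y-y')-\cos(x+x')}{\cosh(y-y')-\cos(x-x')}=\frac1\pi\sum_{k\geq1}\frac{e^{-k|y-y'|}}k\sin kx\sin kx'.
\]
In the rectangle $S:=[0,\pi]\times[-R,R]$ we have $G\geq2c_R\sin x\sin x'$ for some $c_R>0$. Since $\phi_x$ vanishes for $x=0$ and $x=\pi$, we may choose $L_0$ so small that \eqref{phi} gives
\begin{equation}\label{phix}
|\phi_x|\leq c_RM\sin x\qquad\text{in }S .
\end{equation}

\begin{lem}\label{L:nod}
Consider a zero of $\cF$ in $\cO$ with $\vt\neq0$ which satisfies \eqref{N1}.
\begin{itemize}
\item[$(i)$] In $S$ we have $c_RM\sin x\leq v\leq\frac32v_0$.
\item[$(ii)$] We have $\rho>0$ on $(0,\pi)$, so that $z([0,\pi])$ is a graph $x=X(y)$ over $[y_t,y_c]$. For $y\in[y_t,y_c]$, $\psi$ is positive where $|x|<X(y)$ and negative where $X(y)<|x|\leq\pi$.
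\item[$(iii)$] If \eqref{N2} holds as well, then $w(x,t):=\psi(x,y_m+t)-\psi(x,y_m-t)$ satisfies $w\leq-\delta t$ on $\T\times[0,b]$ for some $\delta>0$.
\end{itemize}
\end{lem}
\begin{proof}
As $v_0\geq2c_RM\sin x$, claim $(i)$ follows from \eqref{phix}. On $\Sigma$ we have
\begin{equation}\label{kin}
v=|\nabla\psi|\,\langle\cos\vt\rangle\,\rho,
\end{equation}
and $(ii)$ follows from $(i)$. For $(iii)$, note that $\Delta w=\mathbf 1_D(x,y_m-t)-\mathbf 1_D(x,y_m+t)\geq0$ and $w(\cdot,0)=0$. By $(ii)$ we have $\psi(\cdot,y_c)\leq0\leq\psi(\cdot,y_t)$, with equality only at $x=0$ and at $x=\pi$, respectively. Thus $w(\cdot,b)<0$, and the maximum principle gives the claim.
\end{proof}

The reflection property bounds the height of the wave from above.

\begin{lem}\label{L:bd}
For every element of $\cN$ we have $A<80$ and
\begin{equation}\label{amp}
V:=\max_Sv\geq\Theta(b):=\frac b{12\pi}\log\Big(1+\frac3{2\cosh(\pi^2/b)-1}\Big).
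\end{equation}
Moreover, there is a constant $C_1$, depending only on $\omega_2$, such that in the whole fluid
\begin{equation}\label{mu}
|\mu-\tfrac12|+\big|\nabla\psi-(0,\omega_0(y)y-\tfrac12)\big|\leq C_1(\sqrt A+\ve).
\end{equation}
\end{lem}
\begin{proof}
For $0<t<b$ let $\theta(t):=X(y_m-t)-X(y_m+t)$, which is positive by Lemma \ref{L:nod}. At the point $x=X(y_m+t)$ we have
\[
-w(x,t)=\psi(x,y_m-t)=\int_x^{x+\theta(t)}v(x',y_m-t)\,dx'\leq V\theta(t).
\]
On the other hand, $\Delta w\geq0$, and for each $t'$ we have $\Delta w=1$ on a subinterval of $(0,\pi)$ of length $\theta(t')$. The Green function of the strip $\R\times(0,b)$ is
\[
\frac1{4\pi}\log\Big(1+\frac{2\sin(\pi t/b)\sin(\pi t'/b)}{\cosh(\pi(x-x')/b)-\cos(\pi(t-t')/b)}\Big).
\]
It is at least $3\Theta(b)/b$ when $|x-x'|\leq\pi$ and $t,t'\in I:=[b/3,2b/3]$. Since $w\leq0$ on the boundary of the strip, Green's representation yields
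\[
V\theta(t)\geq\frac{3\Theta(b)}b\int_I\theta(t')\,dt'\qquad\text{for }t\in I .
\]
Integration over $I$ gives \eqref{amp}. Furthermore,
\[
V\leq\frac32\max_Sv_0\leq\frac3{8\pi}\int_\R\log\frac{\cosh t+1}{\cosh t-1}\,dt=\frac{3\pi}8<1.2 .
\]
As $\Theta$ is increasing and $\Theta(40)>1.4$, we get $b<40$.

The function $\chi$ is supported in a strip of height $A$, so $|\nabla N*\chi|\leq C\sqrt A$ with an absolute constant $C$. By \eqref{psi} and \eqref{phi}, it now suffices to prove the estimate for $\mu$. Along $\Sigma^+:=z([0,\pi])$ we have $v\,dx=\psi_y\,dy$, and hence
\begin{equation}\label{id}
\int_{\Sigma^+}v\sin x\,dx=\int_0^\pi(-\psi_y\circ z)\,\rho\sin\xi\,ds=M\big(\mu+O(\sqrt A+\ve)\big).
\end{equation}
We evaluate the left-hand side by means of \eqref{v}. For $y'\in[y_t,y_c]$, Green's formula gives
\begin{equation}\label{Gr}
\Big|\int_{\Sigma^+}F\,dx-\int_0^\pi F(x,y')\,dx\Big|\leq\int_{y_t}^{y_c}\!\int_0^\pi|F_y|\,dx\,dy .
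\end{equation}
We apply this to $F=G(\cdot,p')\sin x$ with $p'\in\Sigma^+$, the logarithmic singularity being removed by excising a small disc. We have
\begin{equation}\label{G1}
\int_0^\pi G(p,p')\sin x\,dx=\tfrac12e^{-|y-y'|}\sin x',
\end{equation}
and $G$ is decreasing in $|y-y'|$. So the right-hand side of \eqref{Gr} is at most $(1-e^{-A})\sin x'$. It follows that $\int_{\Sigma^+}v_0\sin x\,dx=M(\frac12+O(A))$. By \eqref{Gr} and \eqref{phi}, the contribution of $\phi_x$ is $O(\ve M)$. Comparing with \eqref{id} and dividing by $M$, we obtain \eqref{mu}.
\end{proof}

We now fix
\begin{equation}\label{KR}
K:=10C_1+80\max_i|\omega_i|+2,\qquad R:=100+K/\min\{|\omega_i|:\omega_i\neq0\}.
\end{equation}
Taking $\ve\leq1$, we have on $\cN$ that $|\mu|\leq K-1$, that $|\eta|\leq R-1$, and that $|\nabla\psi|\leq K-1$ on $\Sigma$.

\begin{lem}\label{L:oc}
The set $\cN$ is open and closed in the set of zeros of $\cF$ with $\vt\neq0$. It contains $\cC(\tau)$ for all small $\tau>0$.
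\end{lem}
\begin{proof}
Conditions \eqref{N1} and \eqref{N2} are closed. Let $(\mu_j,\vt_j)$ be zeros which either converge to a point of $\cN$, or equal $\cC(\tau_j)$ with $\tau_j\searrow0$. We show that they lie in $\cN$ for large $j$.

In both cases $\rho_j/\|\rho_j\|_\infty$ converges uniformly to a function that is positive on $(0,\pi)$. Write $\rho_j=\rho_j^+-\rho_j^-$ on $[0,\pi]$. The measure of $\{\rho_j^->0\}$ tends to zero, and $\int_0^\pi\rho_j^+\sin\xi_j\,ds\geq M_j/2$ for large $j$. By \eqref{phix}, the contribution of $\rho_j^+$ to \eqref{v} then dominates $|\partial_x\phi_j|$. With \eqref{kin} we get
\[
\delta\rho_j^-(s)\leq\int_0^\pi G(z_j(s),z_j(s'))\rho_j^-(s')\,ds',
\]
where $\delta>0$ does not depend on $j$. The kernel is bounded by $C(1+|\log|s-s'||)$, uniformly in $j$, because the limit is admissible. Hence $\delta\|\rho_j^-\|_\infty\leq o(1)\|\rho_j^-\|_\infty$, and \eqref{N1} holds for large $j$.

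Next, $\psi_j$ converges in $C^1(S)$, and
\[
\frac{w_j(x,t)}t=\int_{-1}^1\partial_y\psi_j(x,y_{m,j}+\lambda t)\,d\lambda .
\]
For large $j$ this is negative on $\T\times(0,b_j]$. In the first case this follows from Lemma \ref{L:nod} $(iii)$, and in the second from $b_j\to0$ and $\mu_*>0$. By Lemma \ref{L:nod} $(ii)$, the inequality $w_j<0$ implies \eqref{N2}.
\end{proof}

\subsection{Existence of water flows of large amplitude}

\begin{thm}[Global bifurcation from $\Lambda_*$]\label{MT1}
Let $\gamma_2\neq0$ and $\gamma_1\neq\gamma_2$. There are constants $L_0,C>0$ such that, for every $L\leq L_0$, problem \eqref{P} has a continuous curve of solutions $(h_\tau,\Sigma_\tau,\psi_\tau)$, $\tau\geq0$. The curve admits local real-analytic reparametrizations and starts at the laminar flow with surface speed $\Lambda_*$. For every $\tau>0$ the following assertions hold.
\begin{itemize}
\item[$(i)$] $\Sigma_\tau$ is a simple real-analytic curve without stagnation points. It descends strictly from the crest at $x=0$ to the trough at $x=L/2$, by less than $13L$.
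\item[$(ii)$] On $[0,L/2]$, $h_\tau$ is strictly increasing if $\gamma_2(\gamma_2-\gamma_1)>0$, and strictly decreasing otherwise. Moreover, $|h_\tau|\leq CL^2e^{-2\pi d_2/L}$.
\item[$(iii)$] The flow has closed streamlines in the top layer if $\gamma_2(\gamma_2-\gamma_1)>0$, and in the bottom layer if $\gamma_1(\gamma_1-\gamma_2)>0$. At least one of these inequalities always holds.
\end{itemize}
Finally,
\begin{equation}\label{stag}
\min_{\Sigma_\tau}|\nabla\psi_\tau|\to0\qquad\text{as }\tau\to\infty .
\end{equation}
\end{thm}
\begin{proof}
We first show that $\cC(\tau)\in\cN$ for all $\tau>0$. Otherwise Lemma \ref{L:oc} gives a $\tau^*>0$ with $\cC((0,\tau^*))\subset\cN$ and $\cC(\tau^*)=(\mu,0)$. Then $A\to0$ as $\tau\nearrow\tau^*$, so $\mu\in[1/3,2/3]$ by \eqref{mu}. By the implicit function theorem $\partial_\vt\cF(\mu,0)$ is not invertible, and therefore $\mu=\mu_*$. For $\tau<\tau^*$ close to $\tau^*$, the point $\cC(\tau)$ thus lies on the local curve, and by \eqref{N1} on its positive half. This means that $\cC(\tau)=\cC(\tau')$ with $0<\tau'\to0$ as $\tau\nearrow\tau^*$. By Theorem \ref{BT} $(ii)$, the numbers $\tau-\tau'$ are multiples of a fixed period. This is impossible, because they are smaller than $\tau^*$ and converge to $\tau^*$. In particular, $\cC$ is not periodic.

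To prove \eqref{stag}, it suffices by Theorem \ref{BT} $(i)$ to show that, for each $\delta>0$, the elements of $\cN$ with $|\nabla\psi|\geq\delta$ on $\Sigma$ lie in a single $\cQ_j$. We have $\|\vt\|_\infty\leq\pi$, since $\sin\vt<0$ on $(0,\pi)$. By the uniform $C^{1+1/2}$ bound on $\psi$, each point of $\Sigma$ has a neighborhood of uniform size in which $\{\psi=0\}$ is a single graph of slope at most one over the tangent line. This graph is an arc of $\Sigma$. A covering argument now bounds the length $2\pi/\langle\cos\vt\rangle$ of one period, and then $|z(s)-z(s')|/|s-s'|$ is bounded from below. The other conditions defining $\cQ_j$ follow from \eqref{KR}.

Assertion $(i)$ is contained in Lemmas \ref{L:nod} and \ref{L:bd}, as $80\ell<13L$. On $\cN$ we have $e^{-R}M\leq-\pi a_1^+\leq e^RM$ and $M<80$. Moreover, $U\ell\to\omega_2d_2$ as $L\to0$. By \eqref{zeta}, $\zeta$ is thus a nonzero multiple of an even function that is $C^2$-close to $\cos x$, and the multiple has the sign of $-\omega_2$. This gives $(ii)$.

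For $(iii)$, let $\omega_2>0$. By \eqref{mu} and \eqref{KR} we have $\psi_y>0$ for $y\geq R$. Also, $\psi=0$ on $\Sigma$ and $\psi(\pi,y_c)<0$. So $\psi$ attains its minimum over the top layer at an interior point with $y<R$. By Lemma \ref{L:nod} $(i)$, this point and all critical points near it lie on $x=\pi$. On that line $\psi$ is analytic and not constant. The minimum is therefore an isolated critical point, surrounded by closed streamlines. If $\omega_1<0$, the same argument applies to the maximum of $\psi$ over the bottom layer.
\end{proof}

\subsection{Existence of water flows of extreme form}
The limit in \eqref{stag} could, a priori, be a laminar flow with a stagnant interface. The next lemma rules this out.

\begin{lem}\label{L:lim}
Every sequence $\tau_j\to\infty$ has a subsequence along which $\zeta_j\to\zeta$ in $C^2$, $\psi_j\to\psi$ locally in $C^1$, and $\Sigma_j\to\Sigma$ in the Hausdorff distance. The limit solves \eqref{PS} and has the following properties.
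\begin{itemize}
\item[$(i)$] There is a $\delta>0$ such that $v\geq\delta\sin x$ in $S$.
\item[$(ii)$] There are numbers $y_t<y_c$ and a continuous function $X:[y_t,y_c]\to[0,\pi]$, with $X(y_t)=\pi$ and $X(y_c)=0$, such that $\Sigma=\{|x|=X(y)\}$ and $D=\{y<y_t\}\cup\{|x|<X(y)\}$.
\item[$(iii)$] $\Sigma$ contains a stagnation point, and every such point lies on $x=0$ or on $x=\pi$. If $y_t<y<y_c$ and $X(y)\in\{0,\pi\}$, then $(X(y),y)$ is a stagnation point.
\item[$(iv)$] $A_0\leq y_c-y_t\leq80$, where $A_0>0$ depends only on $\omega_2$.
\end{itemize}
\end{lem}
\begin{proof}
By the uniform bounds we may assume that $\mu_j$, $M_j$, $y_{c,j}$, $y_{t,j}$, $\zeta_j$, and $\psi_j$ converge. The boundary conditions pass to the limit by Lemma \ref{L:surf}. According to \eqref{mu}, there is an $A_0>0$ such that $A\leq A_0$ implies $|\nabla\psi|\geq1/4$ on $\Sigma$, provided that $L_0$ is small. So \eqref{stag} gives $A_j>A_0$ for large $j$, which proves $(iv)$.

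By \eqref{amp} we then have $\max_Sv_j\geq\Theta(A_0/2)$. On the other hand, \eqref{G1} and Lemma \ref{L:nod} $(i)$ show that $\int_0^\pi v_j\sin x\,dx\leq\frac34M_j$ for $|y|\leq R$. The functions $v_j$ are nonnegative and equicontinuous on $S$, so $M_j$ cannot tend to zero. Now $(i)$ follows from Lemma \ref{L:nod} $(i)$.

For $y\in[y_t,y_c]$, the function $\psi(\cdot,y)$ has a zero in $[0,\pi]$, being a limit of functions that do. By $(i)$ this zero $X(y)$ is unique. Hence $X$ is continuous, $\Sigma_j\to\Sigma$, and $\mathbf 1_{D_j}\to\mathbf 1_D$ almost everywhere. This proves $(ii)$, as well as the equation for $\psi$ and the area condition.

The first part of $(iii)$ follows from \eqref{stag} and $(i)$. The second part holds because $\psi(0,\cdot)\geq0\geq\psi(\pi,\cdot)$ on $[y_t,y_c]$.
\end{proof}

We call the solutions of Lemma \ref{L:lim} \emph{limiting flows}. Assertions $(ii)$ and $(iii)$ of Theorem \ref{MT1} hold for them too, with the same proofs. Their behavior at a stagnation point on the interface is as follows.

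\begin{lem}\label{L:cor}
Let $\omega_2\geq0$, and let $p_0=(0,y_0)\in\Sigma$ be a stagnation point of a limiting flow. Then
\[
X'(y)\to-1\ \text{ as }y\nearrow y_0,\qquad\text{and, if }y_0<y_c,\qquad X'(y)\to1\ \text{ as }y\searrow y_0 .
\]
Moreover, with $\nu=1$ if $y_0=y_c$ and $\nu=2$ otherwise,
\[
|\nabla\psi(p)|=\Big(\frac\nu{2\pi}+o(1)\Big)\,r\log\frac1r\qquad\text{as }r:=|p-p_0|\to0 .
\]
\end{lem}
\begin{proof} See the Appendix. \end{proof}

\begin{rem}\label{R:sym}
The transformation $\psi(x,y)\mapsto-\psi(\pi-x,-y)$ exchanges the two layers, as well as crest and trough, and it replaces $(\omega_1,\omega_2)$ by $(-\omega_2,-\omega_1)$. It preserves properties $(i)$--$(iii)$ of Lemma \ref{L:lim}. The proof of Lemma \ref{L:cor} is local. Its mirror image therefore holds at stagnation points on $x=\pi$, provided that $\omega_1\leq0$.
\end{rem}

\section{Analysis of the limiting flows: the case $\gamma_1\gamma_2\geq0$}\label{Sec4}

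In this case either $\omega_1\geq0$, which means that $|\gamma_2|>|\gamma_1|$, or $\omega_2<0$, which means that $|\gamma_1|>|\gamma_2|$.

\begin{lem}\label{L:gr}
Consider an element of $\cN$ or a limiting flow, and assume that $\partial_y\omega\geq0$ in the sense of distributions. If $\omega_1\geq0$, then $\psi_y<0$ on $\Sigma\cap\{y<y_c\}$. If $\omega_2<0$, then $\psi_y<0$ on $\Sigma\cap\{y>y_t\}$.
\end{lem}
\begin{proof}
Let $\omega_1\geq0$. On $\T\times[-H_1,y_c)$ we consider the continuous function
\[
W:=\psi_y+\frac\psi{y_c-y}=(y_c-y)\,\partial_y\Big(\frac\psi{y_c-y}\Big).
\]
In the sense of distributions it satisfies
\begin{equation}\label{W}
\Delta W-\frac2{(y_c-y)^2}W=\partial_y\omega+\frac\omega{y_c-y}\geq0 .
\end{equation}
Since $\psi(\cdot,y_c)\leq0$, we have
\[
W(x,y)\leq\psi_y(x,y)-\frac{\psi(x,y_c)-\psi(x,y)}{y_c-y},
\]
and the right-hand side tends to zero uniformly as $y\nearrow y_c$. On the bed $\psi_{yy}=\omega_1\geq0$, so that there
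\[
W_y=\psi_{yy}+\frac W{y_c-y}\geq\frac W{y_c-y}.
\]
Hence $W$ has no positive maximum on the bed, and by \eqref{W} it has none in the interior. Thus $W\leq0$. The right-hand side of \eqref{W} does not vanish identically, so the strong maximum principle gives $W<0$ in the interior. On $\Sigma$ we have $W=\psi_y$, and the claim follows.

If $\omega_2<0$, we apply this argument to the transformed flow of Remark \ref{R:sym}. The bed was used only as a horizontal line on which $\psi_{yy}\geq0$. Its role is now played by the image of the line $y=H_2/2$. On that line \eqref{N}, \eqref{psi}, and \eqref{phi} give $\psi_{yy}=\omega_2+O(e^{-H_2/2}+\ve)$, which is negative for small $L$.
\end{proof}

\begin{thm}[The corner of $90^\circ$]\label{MT2}
Let $\gamma_2\neq0$, $\gamma_1\neq\gamma_2$, $\gamma_1\gamma_2\geq0$, and $L\leq L_0$. Then every interface $\Sigma_\tau$ in Theorem \ref{MT1} is the graph of a real-analytic function of $x$. Every sequence $\tau_j\to\infty$ has a subsequence along which the flows converge, as in Lemma \ref{L:lim}, to a solution of \eqref{P} with the following properties.
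\begin{itemize}
\item[$(i)$] The interface is a graph $y=-d_2+f(x)$, where $f$ is continuous, even, and strictly decreasing on $[0,L/2]$. Its height satisfies $A_0L/2\pi\leq f(0)-f(L/2)<13L$.
\item[$(ii)$] The interface carries exactly one stagnation point per period. It is the crest if $|\gamma_2|>|\gamma_1|$, and the trough if $|\gamma_1|>|\gamma_2|$.
\item[$(iii)$] Away from these points $f$ is real-analytic. At these points the one-sided limits of $f'$ are $1$ and $-1$, so that the interface has a corner of $90^\circ$.
\item[$(iv)$] At distance $r$ from the corner, the relative speed is
\[
|\nabla\psi|=\Big(\frac{|\gamma_2-\gamma_1|}{2\pi}+o(1)\Big)\,r\log\frac1r\qquad\text{as }r\to0 .
\]
\end{itemize}
\end{thm}
\begin{proof}
The set of $\tau\geq0$ for which $\cos\vt>0$ on $\T$ is open and contains $0$. It is also closed. Indeed, if $\tau>0$ and $\cos\vt\geq0$, then $\partial_y\omega=\cos\vt\,\delta_\Sigma\geq0$. Lemma \ref{L:gr} gives $-|\nabla\psi|\cos\vt=\psi_y<0$ for $0<s<\pi$, while $\vt(0)=\vt(\pi)=0$. So all the interfaces are graphs.

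The inequality $\partial_y\omega\geq0$ passes to every limiting flow. Let $\omega_1\geq0$. By Lemma \ref{L:gr}, $\psi_y<0$ at all points of $\Sigma$ other than the crest. By Lemma \ref{L:lim} $(iii)$, the crest is then a stagnation point, and $0<X<\pi$ on $(y_t,y_c)$. On this interval $X'=\psi_y/v<0$, so $\Sigma$ is a monotone graph. Assertions $(iii)$ and $(iv)$ follow from Lemma \ref{L:cor}, which applies since $\omega_2\geq1$. The case $\omega_2<0$ follows in the same way with the help of Remark \ref{R:sym}.
\end{proof}

\begin{rem}
Lemma \ref{L:gr} uses the shortness of the wave only to obtain the sign of $v$ and a horizontal line on which $\psi_{yy}$ has the right sign. In a channel the walls provide such a line, and the sign of $v$ is part of \cite[Theorem 1.1]{DMSW}. The first paragraph of the proof above therefore also shows that none of the waves in that theorem overhangs when the two vorticities do not have opposite signs. This holds for all wavelengths and depths.
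\end{rem}

\section{Analysis of the limiting flows: the case $\gamma_1\gamma_2<0$}\label{Sec5}

Here $\omega_1<0<\omega_2$. The right-hand side of \eqref{W} is negative in the bottom layer, so the proof of Lemma \ref{L:gr} no longer applies. On the other hand, Lemma \ref{L:cor} is now available on both axes of symmetry.

\begin{thm}[Right angles for opposite vorticities]\label{MT3}
Let $\gamma_1\gamma_2<0$ and $L\leq L_0$. Every sequence $\tau_j\to\infty$ has a subsequence along which the flows of Theorem \ref{MT1} converge, as in Lemma \ref{L:lim}, to a solution of \eqref{P} with closed streamlines in both layers. Its interface has height between $A_0L/2\pi$ and $13L$. It carries at least one and at most finitely many stagnation points per period, and it is real-analytic elsewhere. Each of these points lies on a line $x\in(L/2)\mathbb Z$, and it is either
\begin{itemize}
\item[$(i)$] a crest or a trough, at which two arcs meet with slopes $\pm1$, or
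\item[$(ii)$] a point of self-contact, at which four arcs meet with slopes $\pm1$.
\end{itemize}
At distance $r\to0$ from such a point, the relative speed is asymptotic to $\frac\nu{2\pi}|\gamma_2-\gamma_1|\,r\log(1/r)$, with $\nu=1$ in case $(i)$ and $\nu=2$ in case $(ii)$.
\end{thm}
\begin{proof}
By Lemma \ref{L:lim}, stagnation points on $\Sigma$ exist and lie on $x=0$ or $x=\pi$. Lemma \ref{L:cor} and Remark \ref{R:sym} give the stated local description at each of them. In particular they are isolated, and hence finite in number. The closed streamlines are obtained as in Theorem \ref{MT1} $(iii)$.
\end{proof}

\begin{rem}
In view of the computations in \cite{DMSW}, we expect that the interfaces remain graphs also for $\gamma_1\gamma_2<0$, so that case $(ii)$ does not occur. We have not proved this. Table \ref{T1} summarizes what is established.
\end{rem}

\begin{table}[h]
\begin{tabular}{|c|c|c|}
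\hline
vorticities & closed streamlines & limiting interface\\
\hline
$\gamma_1\gamma_2\geq0$, $|\gamma_2|>|\gamma_1|$ & top layer & graph, $90^\circ$ corner at the crest\\
\hline
$\gamma_1\gamma_2>0$, $|\gamma_1|>|\gamma_2|$ & bottom layer & graph, $90^\circ$ corner at the trough\\
\hline
$\gamma_1\gamma_2<0$ & both layers & $90^\circ$ corner or $90^\circ$ self-contact\\
\hline
\end{tabular}\\[1ex]
\caption{The end of the curve bifurcating from $\Lambda_*$, for $L\leq L_0$.}\label{T1}
\end{table}

\appendix
\section{}\label{App}

We prove here Lemmas \ref{L:surf}, \ref{L:F}, and \ref{L:cor}.

\begin{proof}[Proof of Lemma \ref{L:surf}]
By \eqref{N} and an integration by parts in $x$,
\[
a_k^\pm=\frac1{2\pi k}\iint\chi\,e^{\pm ky}\cos kx\,dx\,dy,\qquad
N*\chi=\text{const}-\sum_{k\geq1}a_k^\pm e^{\mp ky}\cos kx\quad\text{for }\pm y>R .
\]
The two expressions for $a_k^\pm$ give $|a_k^\pm|\leq e^{kR}\min\{M,2R\}$.

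\medskip\noindent{\em The free surface.}
Put $t:=y-H_2$ and $\beta=(\beta_1,\beta_2):=(\omega_2/U,\widetilde g/U^2)$. Since $\omega_2\neq0$, we have $U^{-1}=O(\ell)$ and $\beta=O(\ell)$. Near the surface we write
\[
\psi=U\big(t+\tfrac12\beta_1t^2+q+\varphi\big)+\text{const}.
\]
Here $q=\sum_{k\geq1}q_ke^{-kt}\cos kx$ belongs to the Banach space with norm $\|q\|:=\sum|q_k|e^{2k}$. The function $\varphi$ is harmonic in $\{t<\zeta(x)\}$ and tends to zero as $t\to-\infty$. The conditions at the surface require that
\begin{equation}\label{A1}
\zeta+\tfrac12\beta_1\zeta^2+q+\varphi\qquad\text{and}\qquad|\nabla(q+\varphi)+(0,1+\beta_1\zeta)|^2+2\beta_2\zeta
\end{equation}
be constant on $t=\zeta(x)$. This problem depends on $L$ only through $\beta$.

Fix $\alpha\in(0,1)$, and let $\zeta\in C^{3+\alpha}(\T)$ be small, even, and of mean zero. The first condition in \eqref{A1} determines $\varphi$ through a Dirichlet problem. We flatten the domain by a map that is the identity for $t\leq-1$. On $\T\times(-\infty,0]$, the Laplacian together with the boundary trace is an isomorphism from $\R\oplus e^{t/2}C^{3+\alpha}$ onto $e^{t/2}C^{1+\alpha}\times C^{3+\alpha}(\T)$. So the flattened $\varphi$ depends analytically on $(\zeta,q,\beta)$, as in \cite[Lemma 2.2]{MM}.

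The second expression in \eqref{A1}, minus its mean, is then an analytic map into the even functions of mean zero in $C^{2+\alpha}(\T)$. It vanishes for $(\zeta,q)=0$. For $\beta=0$ its linearization is
\[
(\zeta,q)\mapsto-2|\partial_x|\big(\zeta+2q|_{t=0}\big),
\]
which is an isomorphism with respect to $\zeta$. The implicit function theorem gives $(\zeta,\varphi)$ as an analytic function of small $(q,\beta)$, with
\begin{equation}\label{A2}
\|\varphi\|_{C^3}\leq C\|q\|,\qquad\big\|\zeta+2q|_{t=0}\big\|_{C^3}\leq C(|\beta|+\|q\|)\|q\| .
\end{equation}
For $t\leq-1$ we have $\varphi=\sum_{k\geq1}\varphi_ke^{kt}\cos kx$, with $|\varphi_k|\leq Ce^k\|q\|$.

\medskip\noindent{\em The bed.}
With $H:=H_1+H_2$, we set
\begin{equation}\label{A3}
\phi:=U\varphi+\sum_{k\geq1}\big(a_k^-e^{-k(y+2H_1)}-U\varphi_ke^{-k(t+2H)}\big)\cos kx .
\end{equation}
Then $N*\chi+\phi$ is constant on the bed. Moreover, \eqref{psi} has the form required near the surface if
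\begin{equation}\label{A4}
q_k=U^{-1}\big(a_k^-e^{-k(H_2+2H_1)}-a_k^+e^{-kH_2}\big)-e^{-2kH}\varphi_k(q,\beta),\qquad k\geq1 .
\end{equation}
For small $L$, the first term on the right has norm at most $C\ell e^{-H_2}\min\{M,1\}$. The second vanishes at $q=0$ and has Lipschitz constant $O(e^{-2H})$. So \eqref{A4} has a unique small solution, and $\|q\|\leq C\ell e^{-H_2}\min\{M,1\}$.

The bound for $\phi$ follows from \eqref{A2} and \eqref{A3}. The bound \eqref{zeta} follows from \eqref{A2} and \eqref{A4}, because all terms in \eqref{A4} except the one containing $a_1^+$ are exponentially smaller than $\ell e^{-H_2}\min\{M,1\}$. Finally, the construction is holomorphic in $\mu$ for complex $|\mu|<K+1$, with the same bounds. Cauchy's estimate gives the bound for $\partial_\mu\phi$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:F}]
We claim that $(\mu,\vt)\mapsto\nabla\psi\circ z$ is analytic with values in $C^{1/2}(\T)$. Fix an admissible $\vt_0$, and let $\vt$ be complex valued with $\|\vt-\vt_0\|_\infty<\delta$. The map $\vt\mapsto z$ is holomorphic with values in $C^1([-2\pi,2\pi])$.

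For small $\delta$, the numbers $a_k^\pm$ are holomorphic in $\vt$ and bounded by $Ce^{k(R+1)}$. Hence the solution of \eqref{A4} is analytic in $(\mu,\vt)$. The series \eqref{A3} converges in a complex neighborhood of $\{|y|\leq R\}$, so $\nabla\phi\circ z$ is analytic as well.

For the integral in \eqref{grad}, we write
\[
N(z(s)-z(s'))=\frac1{4\pi}\log(4J_+J_-),\qquad J_\pm:=\sin\frac{\xi(s)-\xi(s')\pm i(\eta(s)-\eta(s'))}2 .
\]
For $\vt=\vt_0$ and $|s-s'|\leq\pi$, the numbers $|J_\pm|$ are comparable to $|s-s'|$. Replacing $\vt_0$ by $\vt$ changes $J_\pm$ by at most $C\delta|s-s'|$. The kernel is therefore holomorphic in $\vt$ and bounded by $C(1+|\log|s-s'||)$, and its $s$-derivative is bounded by $C/|s-s'|$. So the integral is bounded in $C^{1/2}(\T)$, uniformly in $\vt$, and it is holomorphic in $\vt$ for each $s$. This proves the claim.

It follows that $\cF$ is analytic. Moreover, $\partial_\vt\cF$ is the sum of the multiplication by the even negative function $\partial_n\psi\circ z$ and of an operator that maps through $C^{1/2}(\T)$. The first is an isomorphism of $\X$, and the second is compact.

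At $\vt=0$ we have $\phi=0$ and $\nabla\psi\circ z=(0,-\mu)$. To first order in $\vt$, we have $\xi=s$ and $\eta'=\vt$. In the direction $\sin ks$, the first component of the integral in \eqref{grad} contributes $\sin ks/(2k)$, by \eqref{N}. Of the numbers $a_j^\pm$, only $a_k^\pm$ vary to first order. The linearizations of \eqref{A1} and \eqref{A4} preserve Fourier modes, so $\phi_x$ contributes a multiple $e_k(\mu)\sin ks$. The bound on $e_k$ follows from \eqref{phi}, since $\int_0^\pi|\sin ks|\sin s\,ds\leq2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:cor}]
We move $p_0$ to the origin, identify $p=(x,y)$ with $x+iy$, and set $X:=0$ above the crest. Choose $r_0>0$ so small that $X<1$ on $[-r_0,r_0]$, and let $D_0:=\{|y|<r_0,\ |x|<X(y)\}$. Near the origin, $\psi+\frac1{2\pi}\int_{D_0}\log|p-p'|\,dp'$ has constant Laplacian and is therefore smooth. Here $dp'$ denotes the area element. As $\nabla\psi(0)=0$, we get for small $r=|p|$ that
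\[
\psi_x-i\psi_y=-\frac1{2\pi}\int_{D_0}\Big(\frac1{p-p'}+\frac1{p'}\Big)dp'+O(r).
\]
The region $|p'|<2r$ contributes $O(r)$. Outside it, the integrand equals $-p/p'^2+O(r^2/|p'|^3)$. The integral of $|p'|^{-2}$ over the symmetric difference of $\{|p'|>2r\}$ and $\{|y'|>r\}$ is bounded independently of $r$. Finally, $\int_{-X}^X(x+it)^{-2}dx=-2X/(X^2+t^2)$. Altogether,
\begin{equation}\label{A5}
\nabla\psi=\sigma(r)(-x,y)+O(r),\qquad\sigma(r):=\frac1\pi\int_{r<|t|<r_0}\frac{X(t)}{X(t)^2+t^2}\,dt .
\end{equation}
We have $0\leq-\sigma'(r)\leq1/(\pi r)$, so integration along rays yields
\begin{equation}\label{A6}
\psi=\tfrac12\sigma(r)(y^2-x^2)+O(r^2).
\end{equation}

We claim that $\sigma(r)\to\infty$ as $r\to0$. If not, $\sigma$ is bounded, and $|\nabla\psi|\leq Cr$. By Lemma \ref{L:lim} $(i)$ there is a $\delta>0$ such that, near the origin,
\begin{equation}\label{A7}
\psi(x,y)\leq\psi(0,y)-\delta x^2 .
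\end{equation}
Evaluating this on $\Sigma$, we find that $X(t)\leq C|t|$. The boundedness of $\sigma$ then means that $\int_{-r_0}^{r_0}X(t)t^{-2}dt<\infty$. This has two consequences: $D$ has density zero at the origin, and there are $r_j\searrow0$ with $X(-r_j)/r_j\to0$.

A subsequence of $\psi(r_j\,\cdot)/r_j^2$ converges locally uniformly to a function $P$ that is even in $x$ and satisfies $\Delta P=\omega_2$ and $|P|\leq C|p|^2$ in the plane. By Liouville's theorem and \eqref{A7},
\[
P=-ax^2+(a+\omega_2/2)y^2\qquad\text{with }a\geq\delta .
\]
Since $\omega_2\geq0$, we have $P(0,-1)>0$. But $\psi(X(-r_j),-r_j)=0$ gives $P(0,-1)=0$. This contradiction proves the claim.

By \eqref{A6}, we now have $X(t)/|t|\to1$ as $t\nearrow0$, and also as $t\searrow0$ if $p_0$ is not the crest. By \eqref{A5}, $X'=-\psi_y/\psi_x$ tends to $-1$ and to $1$, respectively. Inserting $X(t)\sim|t|$ into the definition of $\sigma$, we obtain $\sigma(r)\sim\frac\nu{2\pi}\log(1/r)$. The asymptotics of $|\nabla\psi|$ follow from \eqref{A5}.
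\end{proof}

\end{document}
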